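\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\tr}{\mathsf T}
\DeclareMathOperator*{\Res}{Res}

\title{Heights of Random Planar Eulerian Orientations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The faces of a planar Eulerian orientation carry an integer height function. We determine its typical and extreme values in a large random orientation. We treat general maps, 4-valent maps, and the six-vertex model on a random lattice with any weight $\omega\ge0$ per alternating vertex. For $\omega\le2$ put $\kappa=2\pi\arccos(-\omega/2)$. In size $n$, the heights of random faces, multiplied by $\kappa/\log n$, converge up to a common shift to independent logistic variables, while the maximum height is asymptotic to $(\log n)^2/(2\kappa)$. For $\omega>2$ typical heights are bounded in probability and the maximum is asymptotic to an explicit multiple of $\log n$. Thus the model has a roughening transition at $\omega=2$.
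\end{abstract}
\maketitle

\section{Introduction}

A planar Eulerian orientation is a rooted planar map whose edges are directed so that as many enter each vertex as leave it. Their enumeration was proposed by Bonichon, Bousquet-M\'elou, Dorbec and Pennarun \cite{BBDP}. Elvey Price and Guttmann \cite{EG} found functional equations for the general and 4-valent cases, and conjectured the growth rates $4\pi$ and $4\sqrt3\pi$, with logarithmic corrections. Bousquet-M\'elou and Elvey Price \cite{BE20} proved these conjectures. With a weight $\omega$ for each vertex at which the directions alternate, the 4-valent problem becomes the six-vertex model of Kostov \cite{K00} and Zinn-Justin \cite{ZJ}, whose generating function was rigorously determined in \cite{EZ}. Refinements and bijections have followed \cite{BE25,Budd,ADS}.

Much of the interest of these objects lies in their height function, which is a discrete model of a free field coupled to two-dimensional gravity. On the square lattice the six-vertex height function is known to pass from a delocalised phase \cite{DKMO} to a localised one \cite{GP}, and its conformal invariance is the subject of recent work \cite{ADHLM}. On random maps, the papers above count the configurations but leave the size of the heights undetermined. Here we find both the typical and the extreme heights, for every $\omega\ge0$.

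We work with dual maps. A \emph{labelled quadrangulation} is a planar quadrangulation with a function $h$ from its vertices to $\Z$ which changes by $\pm1$ along each edge. Its \emph{size} is its number $n$ of faces; it has $n+2$ vertices and $2n$ edges. The height of an edge is that of its lower end, and the map is \emph{rooted} if an edge of height $0$ is distinguished. A face is \emph{bicoloured} if only two heights occur on it. Rooted labelled quadrangulations are dual to 4-valent Eulerian orientations with a distinguished edge, and bicoloured faces are dual to alternating vertices \cite{EG,BE25}.

Give weight $\omega$ to each bicoloured face, and let $Z_n$ be the total weight of the rooted labelled quadrangulations of size $n$. Choose one of them with probability proportional to its weight, and let $v_1,v_2,\dots$ be independent uniform vertices of it.

\begin{thm}\label{rough}
Let $\omega=-2\cos2\alpha\in[0,2]$, where $\pi/4\le\alpha\le\pi/2$, and let $\kappa=4\pi\alpha$. The following hold as $n\to\infty$.
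\begin{enumerate}
\item[(a)] We have
\[
Z_n\sim\frac{2\kappa\,\rho^{-n}}{n^2\log^2n},\qquad \rho=\frac{\cos\alpha}{16(\pi-2\alpha)\sin^3\alpha},
\]
with $\rho=1/32$ when $\omega=2$.
\item[(b)] Let $\Lambda_0,\Lambda_1,\dots$ be independent, with the logistic density $1/(4\cosh^2(x/2))$. For every $r\ge1$,
\[
\frac{\kappa}{\log n}\bigl(h(v_1),\dots,h(v_r)\bigr)\longrightarrow(\Lambda_1-\Lambda_0,\dots,\Lambda_r-\Lambda_0)
\]
in distribution. The same is true for uniform edges in place of vertices.
\item[(c)] In probability,
\[
\frac{\max h}{\log^2n}\longrightarrow\frac1{2\kappa},\qquad\frac{\min h}{\log^2n}\longrightarrow-\frac1{2\kappa}.
\]
\end{enumerate}
\end{thm}

\begin{thm}\label{flat}
Let $\omega=2\cosh2\chi$ with $\chi>0$, and let $q_c\in(0,1)$ be the least positive root of
\[
\sum_{m\ge0}(-1)^m(2m+1)q^{m(m+1)/2}\cosh\bigl((2m+1)\chi\bigr)=0.
\]
\begin{enumerate}
\item[(a)] There are $c,\rho>0$ such that $Z_n\sim c\rho^{-n}n^{-5/2}$.
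\item[(b)] The laws of $h(v_1)$ are tight, and for $d\ge2$,
\[
\Pr\bigl(h(v_1)-h(v_2)=d\bigr)\longrightarrow q\frac{\partial}{\partial q}\log\frac{(1-q^d)^2}{(1-q^{d-1})(1-q^{d+1})}\bigg|_{q=q_c}.
\]
\item[(c)] Both $\max h/\log n$ and $-\min h/\log n$ tend in probability to $1/\log(1/q_c)$.
\end{enumerate}
\end{thm}

The two classes considered in \cite{EG} are covered as follows.

\begin{cor}\label{EO}
Part (c) of Theorem \ref{rough}, and part (b) for edges, hold with $\kappa=\pi^2$ for a uniform planar Eulerian orientation with $n$ edges. They hold with $\kappa=4\pi^2/3$ for a uniform 4-valent planar Eulerian orientation with $n$ vertices. In particular the number of distinct heights is asymptotic in probability to $\pi^{-2}\log^2n$ in the first case and to $\frac34\pi^{-2}\log^2n$ in the second.
\end{cor}

Theorem \ref{rough}(a) is known for $\omega=0,1$ \cite{BE20}, and the form of the singularity was predicted in \cite{K00}. Our main results are parts (b) and (c) of the two theorems. To our knowledge no limit theorem for these height functions has been published. We have some recollection of an announcement by Elvey Price about the height of a single vertex, so the case $r=1$ of Theorem \ref{rough}(b) and formula \eqref{G} below may be known to him.

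The closest other work concerns loop models. Kostov \cite{K92} calculated continuum correlation functions of related height models by physical methods. Borot, Bouttier and Duplantier \cite{BBD} studied the number of loops surrounding one point in $O(\mathsf n)$ models with $\mathsf n<2$. At $\omega=2$ our level lines are the loops of the Fortuin--Kasteleyn model with cluster weight $4$, for which scaling limits are given in \cite{DHPW,OAI}. Budd \cite{Budd} expects the level lines at $\omega=0$ to converge to $\mathrm{CLE}_4$ on critical Liouville quantum gravity. Convergence of macroscopic loops does not determine the heights studied here, which accumulate over all intermediate scales.

In Section 2 we calculate the generating functions of maps with any number of marked vertices at prescribed heights. In Section 3 we analyse them and prove parts (a) and (b). Section 4 deals with the extremes. There the first moment gives twice the correct constant when $\omega\le2$, because the highest parts of the map are small, and heights vary less in small maps. We obtain the correct constant by combining a branching process with reflection positivity.

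\section{Functional equations}

In this section $\omega=-2\cos2\alpha\in[0,2]$, $\beta=\pi/2-\alpha$, and $t>0$ is small. Expressions which are indeterminate at $\beta=0$ are understood as limits. Unrooted objects are always counted with the reciprocal of their number of automorphisms.

We write $q=e^{-\eps}$, and use the Jacobi functions $\vt_1,\dots,\vt_4$ of nome $q^{1/2}$, so that
\[
\vt(z):=\vt_1(z)=2\sum_{m\ge0}(-1)^mq^{(2m+1)^2/8}\sin(2m+1)z .
\]
Let $f=\vt'(\alpha)/\vt(\alpha)$, and let $\wp$ be the Weierstrass function with periods $\pi$ and $i\eps/2$. We need the following series, in which $t$ counts faces.
\begin{itemize}
\item Let $E(t)=\sum_{n\ge0}Z_nt^n$. The term $Z_0=1$ counts the map consisting of a single edge.
\item Given a finite set $J$ and real numbers $(\theta_j)_{j\in J}$, let $E_J(t)$ count the same maps with distinct marked vertices $(v_j)_{j\in J}$ and the extra weight $\prod_je^{i\theta_jh(v_j)}$. We write $\theta_J=\sum_{j\in J}\theta_j$.
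\item Let $G_d(t)=G_{-d}(t)$ count unrooted labelled quadrangulations of positive size with an ordered pair of distinct marked vertices, at heights $0$ and $d$.
\item Let $q=q(t)=t+O(t^2)$ be defined by
\begin{equation}\label{tq}
t=\frac{\cos\alpha}{8\sin^3\alpha}\,\frac{\partial}{\partial\eps}\frac1f=\frac{q\,\Xi'(q)}{\bigl(1+2(\omega+2)\Xi(q)\bigr)^2},\qquad \Xi(q)=\sum_{m\ge1}\frac{q^m}{1+\omega q^m+q^{2m}} .
\end{equation}
This is the series $q$ of \cite{EZ}. The two forms agree because the product formula for $\vt$ gives $f=(1+2(\omega+2)\Xi)\cot\alpha$.
\end{itemize}
For example,
\begin{gather*}
E=1+(2+2\omega)t+(10+16\omega+9\omega^2)t^2+\cdots,\\
q=t+(6+6\omega)t^2+\cdots,\qquad G_2=t+(\tfrac92+6\omega)t^2+\cdots.
\end{gather*}
We shall prove that
\begin{equation}\label{G}
\sum_{d\in\Z}G_d=\log\frac qt,\qquad G_d=\log\frac{(1-q^d)^2}{(1-q^{d-1})(1-q^{d+1})}\quad(d\ge2).
\end{equation}
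The coefficients on both sides are polynomials in $\omega$, so \eqref{G} then holds for all $\omega$.

To state the equations for $E_J$, put $T=2\pi/\eps$ and $z=-i\eps(\zeta-\frac12)/2$, and define
\begin{gather*}
X(\zeta)=\frac{e^{i\alpha}\cot\alpha}{2}\,\frac{\vt'(0)\vt(z+\alpha)}{\vt'(\alpha)\vt(z)},\qquad U(\zeta)=b\wp(z),\qquad b=\frac{i\cos\alpha}{16tf^2\sin^3\alpha},\\
B_\theta(\zeta)=\sum_{k\in\Z}\frac{\eps^2e^{ik\theta}}{4\sinh^2(\eps(\zeta-k)/2)} .
\end{gather*}
These functions have period $iT$. Under $\zeta\mapsto\zeta+1$ they are multiplied by $e^{2i\alpha}$, $1$ and $e^{i\theta}$ respectively. For every $T>0$ the function $X$ is real on the imaginary axis, where it has a minimum and a maximum. Since $X'/X$ is elliptic of order two, these two points $e_1,e_2$ are its only zeros modulo periods, and they are simple. Near each of them let $\sigma$ be the non-trivial involution with $X\circ\sigma=X$, and write $\Delta g=g-g\circ\sigma$.

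We shall show that there are meromorphic functions $U_J$ and $\varphi_J=U_JX'/X$, for $J\neq\emptyset$, satisfying
\begin{align}
\varphi_{\{j\}}(\zeta)&=\int_{-1/2}^{1/2}B_{\theta_j}(\zeta+s)\,ds,\label{one}\\
\intertext{and, for $|J|\ge2$,}
\varphi_J(\zeta)&=-\sum_{e\in\{e_1,e_2\}}\Res_{\xi=e}\Bigl(\int_e^{\xi}B_{\theta_J}(\zeta-s)\,ds\Bigr)\frac{X'(\xi)}{4X(\xi)}\sum_{\emptyset\ne K\subsetneq J}\frac{\Delta U_K(\xi)\,\Delta U_{J\setminus K}(\xi)}{\Delta U(\xi)},\label{rec}\\
\varphi_J(\tfrac12)&=t\eps f\tan\alpha\,(\omega+2\cos\theta_J)\,E_J(t).\label{EJ}
\end{align}
As $B_\theta$ has no residues, the paths of integration are immaterial. Equation \eqref{rec} is a twisted form of the topological recursion of Eynard and Orantin \cite{EO,BEO}. We derive it directly.

\subsection{Clusters and rings}\label{rings}

The decomposition used here is that of \cite{K00,EZ}, in the language of nested loops \cite{BBG}. In each face draw a \emph{diagonal} joining two opposite corners of equal height. There are two choices in a bicoloured face and one in any other face. A \emph{cluster} is a connected component of the graph formed by the vertices and the diagonals.

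Each triangle has one diagonal side, and its other two sides join heights $k$ and $k+1$ for some $k$. By crossing these other sides we arrange the triangles in cyclic sequences, called \emph{rings} of \emph{level} $k+\frac12$. A ring joins a face of a cluster of height $k$ to a face of a cluster of height $k+1$. If these faces have degrees $p$ and $p'$, the ring is described by a cyclic word with $p$ letters of one kind and $p'$ of another. Degree $0$ occurs when the cluster is a single vertex. Each ring separates the sphere, so the clusters and rings form a tree. Conversely, any such assembly of clusters and rings is a labelled quadrangulation with diagonals.

Let $w=e^{i\beta}$. Give a triangle weight $w$ if its third corner is higher than its diagonal, and $w^{-1}$ otherwise. As $w^2+w^{-2}=\omega$, summing over the diagonals gives the correct face weights. Give weight $t$ to each diagonal, and weight $u_k$ to each vertex of height $k$, where $|u_k|\le2$. Let $W_{k,p}$ count assemblies in which one face of degree $p$, in a cluster of height $k$, is left empty and has a marked side. Put $W_{k,0}=u_k$ and
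\begin{gather*}
W_k(x)=\sum_{p\ge0}W_{k,p}x^{-p-1},\qquad Y_k(x)=2W_k(x)-x/t+g_k(x),\\
g_k(x)=w^2W_{k+1}(w-w^2x)+w^{-2}W_{k-1}(w^{-1}-w^{-2}x).
\end{gather*}

\begin{prop}\label{loop}
The function $Y_k^2$ extends holomorphically to $|x|<1/5$. When $u\equiv1$ it has exactly two zeros $x_1<x_2$ there, and they are real and simple.
\end{prop}

\begin{proof}
An assembly with $m\geq1$ diagonals has $O(m)$ edges, and $p\le2m$. So there are at most $C^m$ of them, and $W_k=u_k/x+O(t)$ converges for $|x|\ge1/10$.

Consider the ways to fill a face of degree $p$ with a marked side, using a ring which goes up. Read from the marked side, the ring is a word counted by $[x^{p-1}y^{p'}]\,w/(1-wx-y/w)$. Multiplying by $W_{k+1,p'}$ and summing over $p'$ gives the coefficient of $x^{p-1}$ in the first term of $g_k$. Rings which go down give the second term. Deleting the marked edge of the cluster now yields Tutte's equation
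\[
W_{k,p}=t\sum_{i+j=p-2}W_{k,i}W_{k,j}+t\sum_{m\ge1}W_{k,p+m-2}\,[x^{m-1}]g_k\qquad(p\ge1).
\]
This says that the Laurent series of $W_k^2-(x/t-g_k)W_k$ has no negative powers, so $Y_k^2$ is holomorphic. When $u\equiv1$ it gives $t^2Y_k^2=x^2-4t+O(t|x|+t^2)$. By Rouch\'e's theorem there are just two zeros, near $\pm2\sqrt t$. They are real, because the symmetry $h\mapsto-h$ exchanges $w$ and $\bar w$ and so makes all coefficients real.
\end{proof}

Put $u_k=1+\sum_js_je^{ik\theta_j}$, and let $D_J$ denote $\prod_{j\in J}\partial/\partial s_j$ evaluated at $s=0$. For $J\ne\emptyset$, the function $D_JY_k$ is a holomorphic function divided by $Y_k^{2|J|-1}$. Hence for every $J$, the function $D_JW_k$ extends to the complement of $I=[x_1,x_2]$, and $D_JY_k$ has opposite boundary values on the two sides of $I$.

\subsection{The parametrisation}

This step follows \cite{K00} and \cite[Section 3]{EZ}. Let $x_*=1/(2\sin\alpha)$ and $\lambda=e^{-2i\alpha}=-w^2$. In the variable $X=x_*-x$, the map $x\mapsto w-w^2x$ becomes $X\mapsto\lambda X$. For $\beta>0$ define
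\[
V_k(X)=XW_k(x_*-X)-\lambda XW_{k+1}(x_*-\lambda X)+\frac{X^2}{t(1-\lambda^{-2})}-\frac{x_*X}{t(1-\lambda^{-1})}.
\]
For $u\equiv1$ this is holomorphic outside the disjoint slits $x_*-I$ and $\lambda^{-1}(x_*-I)$. Direct substitution gives
\begin{equation}\label{glue}
V_k(X)-V_{k-1}(X/\lambda)=XY_k(x_*-X).
\end{equation}
On the other hand $V_k(X)+V_{k-1}(X/\lambda)$ does not involve $W_k$, and so is holomorphic near $x_*-I$.

\begin{prop}\label{param}
Let $u\equiv1$ and $q=q(t)$. Then $X(\zeta)$ maps the cylinder $\{0<\Re\zeta<1\}/iT\Z$ conformally onto the complement of the two slits in the Riemann sphere, the left boundary going to $x_*-I$. Near $e_1$ and $e_2$ we have $\Delta U=XY_0(x_*-X)$ for $\Re\zeta>0$.
\end{prop}

\begin{proof}
By continuity we may assume $\beta>0$. For some $T=2\pi/\eps$ there is a conformal map $\tilde X$ of the stated kind. The reflection exchanging the slits corresponds to $\zeta\mapsto1-\bar\zeta$. So we may assume $\tilde X(\frac12)=\infty$, and $\tilde X$ continues meromorphically by $\tilde X(\zeta+1)=\lambda^{-1}\tilde X(\zeta)$. Then $\tilde X\vt(z)/\vt(z+\alpha)$ is elliptic with at most one simple pole, and so is constant.

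Consider the function equal to $V_k(\lambda^k\tilde X(\zeta))$ for $k<\Re\zeta<k+1$. When $\zeta$ crosses the line $\Re\zeta=k$, the point $\lambda^k\tilde X$ crosses $x_*-I$, where $Y_k$ changes sign. By \eqref{glue} and the sentence after it, our function is analytic across this line. It is therefore elliptic, with a single double pole, and so is an affine function of $\wp(z)$. Comparing the terms in $z^{-1}$ and $z^{-2}$ with those of the polynomial part of $V_0$ shows that $\tilde X=X$, and that the coefficient of $\wp$ is $b$. Now \eqref{glue} gives the formula for $\Delta U$.

It remains to identify $\eps$. Since $W_0\sim1/x$ at infinity, $\int_0^{iT}U\,dX/X=-2\pi i$. On this path $z=y+i\eps/4$ with $0\le y\le\pi$. We have $\wp=\text{const}-(\vt'/\vt)'$ and
\[
\frac{\vt'}{\vt}(y+i\eps/4)=-i+2\sum_{m\ge1}\frac{\sin2my}{\sinh(m\eps/2)},\qquad \frac{\partial f}{\partial\eps}=-\sum_{m\ge1}\frac{m\sin2m\alpha}{\sinh^2(m\eps/2)}.
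\]
By Parseval's formula the integral is $4\pi b\,\partial f/\partial\eps$, which gives \eqref{tq}. As $t\to0$ the slits shrink and $\eps\to\infty$, so $e^{-\eps}=q(t)$.
\end{proof}

\subsection{Maps with marked vertices}

For $J\ne\emptyset$ define $U_J(\zeta)=(D_JV_k)(\lambda^kX(\zeta))$ in the strip $k<\Re\zeta<k+1$. The polynomial part of $V_k$ has disappeared, so this also makes sense for $\beta=0$.

\begin{prop}
Equations \eqref{one}, \eqref{rec} and \eqref{EJ} hold.
\end{prop}

\begin{proof}
As in the last proof, $U_J$ continues across the lines $\Re\zeta=k$. It is meromorphic, with poles of order at most $2|J|-1$ at the translates of $e_1,e_2$ and no others. Shifting all heights shows that $U_J(\zeta+1)=e^{i\theta_J}U_J(\zeta)$.

Since $V_k(0)=0$, the function $\varphi_J$ is regular at the zeros of $X$. Since $(D_JV_k)(\infty)=D_J(u_{k+1}-u_k)$, it has at most a simple pole at $k+\frac12$, with residue $D_J(u_k-u_{k+1})$. An entire function with period $iT$ which is multiplied by $e^{i\theta}\ne1$ under $\zeta\mapsto\zeta+1$ is zero, by Liouville's theorem. So it suffices to compare polar parts in \eqref{one} and \eqref{rec}; the case $e^{i\theta_J}=1$ follows by continuity.

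If $|J|=1$, the zeros of $X'$ cancel the poles at $e_1$ and $e_2$. The residues at $k+\frac12$ then give
\begin{equation}\label{coth}
\varphi_{\{j\}}(\zeta)=\frac\eps2\sum_{k\in\Z}e^{ik\theta_j}\Bigl(\coth\frac{\eps(\zeta-k-\frac12)}2-\coth\frac{\eps(\zeta-k+\frac12)}2\Bigr),
\end{equation}
which is \eqref{one}.

If $|J|\ge2$, the only poles are at the translates of $e_1,e_2$. Near $e\in\{e_1,e_2\}$ both $U_J+U_J\circ\sigma$ and
\[
X^2D_J(Y_0^2)=2\Delta U\,\Delta U_J+\sum_{\emptyset\ne K\subsetneq J}\Delta U_K\,\Delta U_{J\setminus K}
\]
are holomorphic, while $\Delta U$ and $X'$ have simple zeros. So $\varphi_J$ has the same polar part at $e$ as $-X'\sum_K\Delta U_K\Delta U_{J\setminus K}/(4X\Delta U)$. The corresponding differential changes sign under $\sigma$, so it has no residue. As $B_\theta(\zeta)=\zeta^{-2}+O(1)$, the right side of \eqref{rec} has exactly this polar part.

For \eqref{EJ}, let $C_k$ count labelled quadrangulations, including the single edge, with a marked edge of height $k$. An empty face of degree $1$ is bounded by a loop. Remove the loop and the triangle on its other side, and close the resulting digon. This shows that $W_{k,1}=t(wC_k+w^{-1}C_{k-1})$. In the expansion at infinity,
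\[
[X^{-1}]V_0=W_{0,1}+w^{-2}W_{1,1}-x_*(u_0+w^{-2}u_1).
\]
Since $D_JC_k=e^{ik\theta_J}E_J$, we obtain
\begin{equation}\label{coef}
w[X^{-1}]D_JV_0=t(\omega+2\cos\theta_J)E_J-x_*D_J(wu_0+w^{-1}u_1).
\end{equation}
If $D_JV_0$ vanishes at infinity, then $X\sim e^{i\alpha}\cot\alpha/(2fz)$ shows that the left side equals $\varphi_J(\frac12)\cot\alpha/(\eps f)$. For $|J|\ge2$ this proves \eqref{EJ}.
\end{proof}

\begin{prop}
Both equations in \eqref{G} hold.
\end{prop}

\begin{proof}
Take $|J|=1$ and $\theta_J=0$. Then $D_JV_0$ vanishes at infinity, and \eqref{coth} telescopes to $-\eps$. So \eqref{coef} reads
\[
(\omega+2)\sum_{n\ge0}(n+2)Z_nt^{n+1}=1-\frac{\cot\alpha}f .
\]
Differentiating, and using \eqref{tq} and $\omega+2=4\sin^2\alpha$, we find
\begin{equation}\label{deps}
\sum_{n\ge0}(n+1)(n+2)Z_nt^n=-2t\frac{d\eps}{dt}.
\end{equation}
Hence $\log(q/t)=\sum_{n\ge1}(n+1)(n+2)Z_nt^n/(2n)$, which is $\sum_dG_d$.

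Now fix $d\ge2$, and let a dot denote $\partial/\partial u_d$ at $u\equiv1$. For $|k|\le1$ we have $\dot W_k=O(x^{-2})$, so $\dot W_k$ has a bounded primitive $\Psi_k$ outside $I$ which vanishes at infinity. Put
\[
\Phi(x)=-\Psi_1(w-w^2x)-\Psi_{-1}(w^{-1}-w^{-2}x),
\]
so that $\Phi'=\dot g_0$. In a map counted by $G_d$, the second marked vertex lies inside one face of the cluster of the first. Therefore
\[
G_d=\Phi(0)+\sum_{p\ge1}\frac1pW_p^\bullet\,[x^{p-1}]\dot g_0=\sum_{p\ge0}W^\bullet_p\,[x^p]\Phi .
\]
Here $\Phi(0)$ accounts for a cluster consisting of one vertex, and $W_p^\bullet$ counts the assemblies of $W_{0,p}$ with a marked vertex in the cluster containing the empty face.

Differentiate Tutte's equation with respect to the vertex weight of that cluster, keeping $g_0$ fixed. This shows that $Y_0\sum_pW_p^\bullet x^{-p-1}$ is holomorphic near $I$. By Liouville's theorem the sum is $((x-x_1)(x-x_2))^{-1/2}$. Hence $G_d=\int\Phi\,d\nu$, where $\nu$ is the arcsine law on $I$.

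Since $\dot Y_0=(2\Psi_0+\Phi)'$ changes sign across $I$, the expression
\[
\Psi_0(x+i0)+\Psi_0(x-i0)+\Phi(x)
\]
is constant on $I$. The first two terms have total $\nu$-average $2\Psi_0(\infty)=0$, by the mean value property in the exterior of $I$. So the constant is $G_d$. Also
\[
\dot V_k(X)\,\frac{dX}X=-d\bigl(\Psi_k(x_*-X)-\Psi_{k+1}(x_*-\lambda X)\bigr)\qquad(k=-1,0).
\]
Thus the same constant is the integral of these differentials from $\zeta=-\frac12$ to $\zeta=\frac12$. By Fourier inversion, the integrand is the coefficient of $e^{id\theta_j}$ in \eqref{coth}. Its integral is
\[
\log\frac{\sinh^2(\eps d/2)}{\sinh(\eps(d-1)/2)\sinh(\eps(d+1)/2)},
\]
as required.
\end{proof}

We have $e^{G_d}-1=q^{d-1}(1-q)^2/((1-q^{d-1})(1-q^{d+1}))$. Consequently
\begin{equation}\label{Gbound}
\tfrac12(1-q)^2q^{d-1}\le G_d\le q^{d-1}\qquad(d\ge2,\ 0<q<1).
\end{equation}

\section{Analysis of generating functions}

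From now on $\rho$ is the radius of convergence of $E$, and we write $\delta=1-t/\rho$ and $L=\log n$. A \emph{slit neighbourhood} of $\rho$ is a set $\{0<|\delta|<\delta_0,\ |\arg\delta|<\pi\}$. For $\omega\le2$ we put $\mu=e^{-2\alpha T}$ if $\beta>0$, and $\mu=Te^{-\pi T}$ if $\beta=0$. The letter $c$ denotes various positive constants.

\subsection{The dominant singularity}

\begin{prop}\label{local}
For every $\omega\ge0$ we have $\sum nZ_n\rho^n<\infty$, and $q(t)$ continues analytically to a slit neighbourhood of $\rho$. If $\omega>2$, then $q_c-q\sim c\sqrt\delta$ as $\delta\to0$. If $\omega\le2$, then $\rho$ has the value in Theorem \ref{rough}, and as $\delta\to0$ we have $|\Im T|<3$, $\Re T\to\infty$ and
\[
\eps\sim\frac\kappa{\log(1/\delta)},\qquad\mu\sim c\eps\delta,\qquad-t\frac{d\eps}{dt}\sim\frac{\eps^2}{\kappa\delta}.
\]
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{mono}
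\frac{dt}{d\eps}=-\frac{\cos\alpha}{64\sin^3\alpha}\,\frac{\vt'(0)^2\,\vt_2'(\alpha)\vt_3'(\alpha)\vt_4'(\alpha)}{\vt'(\alpha)^3}.
\end{equation}
Write $\partial=8\,\partial/\partial\eps$, and use primes for derivatives in $\alpha$. The heat equation $\partial\vt=\vt''$ gives $\partial f=f''+2ff'$. With $f''=-\wp'$ and $\wp'''=12\wp\wp'$, this leads to
\[
f^3\partial^2(1/f)=4\wp'f^3+4\wp''f^2+12\wp\wp'f+2\wp'^2=4\wp'\prod_{a}\Bigl(f+\frac{\wp'}{2(\wp-a)}\Bigr),
\]
where $a$ runs over the values of $\wp$ at the three half-periods. The three factors are $\vt_j'/\vt_j$ for $j=2,3,4$. Since $\wp'=-2\vt'(0)^2\vt_2\vt_3\vt_4/\vt^3$, equation \eqref{mono} follows.

Suppose $\omega\le2$ and $0<q<1$. By the product formulae no $\vt_j'$ vanishes in $(0,\pi/2)$. At $\pi/2$ the functions $\vt_1',\vt_3',\vt_4'$ have simple zeros and $\vt_2'\neq0$. So $dt/dq>0$ for $0<q<1$. Jacobi's imaginary transformation gives
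\[
f=\frac{4\beta}{\eps}g(T),\qquad g(T)=1+\frac\pi\beta\sum_{m\ge1}\frac{\sinh2m\beta T}{\sinh m\pi T},\qquad t=\frac{\cos\alpha}{32\beta\sin^3\alpha}\Bigl(\frac1g+\frac{Tg'}{g^2}\Bigr).
\]
For the moment let $\rho$ denote the prefactor in the last formula. As $\Re T\to\infty$ with $\Im T$ bounded, we have $g-1\sim c\mu$ and $g'\sim-2\alpha(g-1)$. Hence $\delta\sim cT\mu$ and $d\log\delta/dT\to-2\alpha$. On a half-strip $\{\Re T>T_0,\ |\Im T|<3\}$, the function $-\log\delta$ has a derivative with positive real part, so it is injective. As $6\alpha>\pi$, its image contains all points with large real part and imaginary part in $[-\pi,\pi]$. Inverting it gives the continuation and the three estimates.

Suppose now $\omega>2$, so that $\alpha=\pi/2+i\chi$, and let $0<q<e^{-2\chi}$. Up to sign, $\vt_1',\vt_2',\vt_3',\vt_4'$ at $\alpha$ equal $\vt_2',\vt_1',\vt_4',\vt_3'$ at $i\chi$. The series for $i\vt_2'(i\chi)$ and $i\vt_3'(i\chi)$ have terms of one sign, so these do not vanish.

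The function $\vt_4(iy)$ has simple zeros at $y=\eps/4,3\eps/4,\dots$. By the product formula, its logarithmic derivative with respect to $\cosh2y$ is negative for $0<y<\eps/4$ and decreasing for $\eps/4<y<3\eps/4$. By quasi-periodicity it is positive at $y=\eps/2$. As $\chi<\eps/2$, we deduce that $\vt_4'(i\chi)\ne0$. Finally,
\[
i\frac{\vt_1'}{\vt_1}(i\chi)=\coth\chi-4\sinh2\chi\sum_{m\ge1}\frac{q^m}{(1-q^me^{2\chi})(1-q^me^{-2\chi})}
\]
has negative derivative in $q$, and decreases from $\coth\chi$ to $-\infty$. Thus the first zero of $dt/dq$ is $q_c$, and it is simple. This gives the square root behaviour at $\rho:=t(q_c)$.

In both cases $\log(q/t)$ is analytic and bounded along $[0,\rho)$, and singular at $\rho$. Its coefficients $(n+1)(n+2)Z_n/(2n)$ are non-negative. By Pringsheim's theorem $\rho$ is its radius of convergence, and the series converges at $\rho$.
\end{proof}

To exclude other singularities we use Tutte's block decomposition \cite{T63}, in its form for quadrangulations \cite{FlS}. Every rooted quadrangulation of positive size arises in exactly one way from a rooted \emph{core}, which is a quadrangulation without multiple edges, by substituting a rooted quadrangulation or a single edge for each edge of the core. A quadrangulation is substituted by opening its root edge into a digon. We shift its heights to match those of the edge it replaces. If $S_m$ is the total weight of labelled cores of size $m$, then
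\begin{equation}\label{block}
E=1+\sum_{m\ge1}S_mt^mE^{2m}.
\end{equation}

Let $\PP$ be the law on rooted labelled quadrangulations of all sizes which is proportional to their weight at $t=\rho$. As in \cite{Ad,FlS}, iterating the decomposition turns $\PP$ into a Galton--Watson tree. Each node is a leaf with probability $1/E(\rho)$. With probability $S_m\rho^mE(\rho)^{2m-1}$ it instead carries a core of size $m$, and has one child for each edge of that core. Give a child the height of its edge. A map of size $n$ then corresponds to a tree with $2n+1$ nodes, and the heights of the non-root nodes are those of the edges of the map, with multiplicity. By Proposition \ref{local} the expected number of nodes is finite. So the mean offspring number satisfies
\[
\mathfrak m=\sum_m2mS_m\rho^mE(\rho)^{2m-1}<1 .
\]

\begin{prop}\label{global}
Let $|t_0|=\rho$ and $t_0\ne\rho$. Then $E$, $q$ and each $E_J$ are analytic in a neighbourhood of $t_0$. For fixed $J$, the neighbourhood and a bound for $|E_J|$ on it can be chosen independently of the real numbers $\theta_j$.
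\end{prop}

\begin{proof}
As $Z_0,Z_1>0$, we have $|E(t_0)|<E(\rho)$. So the right side of \eqref{block} is analytic in $(t,E)$ near $(t_0,E(t_0))$, and its derivative in $E$ has modulus at most $\mathfrak m$ there. The implicit function theorem shows that $E$ is analytic at $t_0$. By \eqref{deps}, so is $q$.

Let $\hat E_J$ be the part of $E_J$ in which neither end of the root edge is marked. Then $E_J$ is a linear combination of the $\hat E_K$, $K\subseteq J$, with bounded coefficients. Distribute the marks among the vertices of the core and the substituted maps. For $J\neq\emptyset$ this gives $\hat E_J=\mathfrak m_J\hat E_J+P_J$. Here $\mathfrak m_J$ accounts for placing all the marks in one substituted map, so $|\mathfrak m_J|\le\mathfrak m$ near $t_0$. The term $P_J$ is a polynomial in the $\hat E_K$ with $\emptyset\ne K\subsetneq J$. Its coefficients have the form $\sum_{2m\ge l}c_mt^mE^{2m-l}$, with $c_m=O(m^{|J|}S_m)$ uniformly in the $\theta_j$. These series converge uniformly near $t_0$, and the result follows by induction on $|J|$.
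\end{proof}

Thus $q$ is analytic in a $\Delta$-domain, and the transfer theorem \cite[Theorem VI.3]{FS} applies to \eqref{deps}. The right side of \eqref{deps} is asymptotic to $2\kappa/(\delta\log^2(1/\delta))$ when $\omega\le2$, and to $c\delta^{-1/2}$ when $\omega>2$. This proves part (a) of both theorems.

\subsection{The typical heights}

Let $\ell(x)=\pi x/\sinh\pi x$, which is the characteristic function of $\Lambda_0$.

\begin{prop}\label{scaling}
Let $\omega\le2$ and $|J|=r\ge2$. There is a constant $\gamma_r$ such that, as $t\to\rho$ in a slit neighbourhood,
\[
E_J(t)=\eps^2\delta^{1-r}\Bigl(\gamma_r\,\ell(y_J)\prod_{j\in J}\ell(y_j)+o(1)\Bigr),\qquad y_j=\frac{\theta_j}{|\eps|},\quad y_J=\sum_{j\in J} y_j,
\]
uniformly for bounded $y_j$.
\end{prop}

\begin{proof}
The points $e_1,e_2$ depend analytically on $T>0$. So \eqref{one} and \eqref{rec} express $\varphi_J(\frac12)$ as a meromorphic function of $T$ near the positive axis, and \eqref{EJ} persists by analytic continuation. We estimate the ingredients as $\Re T\to\infty$ with $|\Im T|<3$. In this regime $\eps\to0$ and $\arg\eps\to0$.

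\emph{The functions $X$ and $\Delta U$.} Jacobi's transformation gives
\begin{align*}
\frac{X'}X&=2i\alpha+\pi\sum_{m\in\Z}\bigl(\tan\pi(\zeta+imT)-\tan(\pi(\zeta+imT)+i\alpha T)\bigr),\\
\Delta U&=-\frac{i\pi^2\rho}{2tg^2}\,\frac{\Delta\Sigma}{\beta},\qquad\text{where }\Sigma(\zeta)=\sum_{m\in\Z}\sec^2\pi(\zeta+imT).
\end{align*}
We use two charts, $\zeta=s-i\alpha T/\pi$ and $\zeta=s$, with $s$ bounded. In the first $X'/X\to-\pi\tan\pi s-2i\beta$, and in the second $X'/X\to\pi\tan\pi s-2i\beta$. Let $s_0=(i/\pi)\operatorname{artanh}(2\beta/\pi)$. Then one critical point, say $e_1$, tends to $-s_0$ in the first chart, and $e_2$ tends to $s_0$ in the second. The limiting zeros are simple, so the involutions $\sigma$ converge as well.

We claim that $\Delta U/\mu$ near $e_1$, and $\Delta U$ near $e_2$, converge to functions with a simple zero at $-s_0$ and $s_0$ respectively. In the first chart $\Sigma=8e^{-\pi T}\cosh(2\beta T-2\pi is)+O(|e^{-4\alpha T}|+|e^{-4(\pi-\alpha)T}|)$, and in the second $\Sigma\to\sec^2\pi s$. If $\beta>0$, the first expression is asymptotic to $4\mu e^{-2\pi is}$. The claim follows in this case, because $e^{-2\pi is}$ and $\sec^2\pi s$ have non-zero derivatives at $\mp s_0$.

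If $\beta=0$, then $\sigma(s)=-s$ in both charts, and $\Delta\Sigma/\beta$ means $\partial_\beta\Delta\Sigma$. The estimates above are uniform for small complex $\beta$, so they may be differentiated in $\beta$. In the first chart this gives $-32i\mu(\sin2\pi s+o(1))$. In the second it gives the limit $(\sec^2\pi s)'\,\partial_\beta\sigma(s)$, where $\partial_\beta\sigma(0)=2\,ds_0/d\beta\ne0$. This proves the claim. It also shows that the recursion has no poles in $T$ in a sufficiently distant half-strip, so that $E_J$ continues to a fixed slit neighbourhood for all small $\theta_J$.

\emph{The function $B_\theta$.} Let $y=\theta/|\eps|$ be bounded. By dominated convergence, $B_\theta(s)\to\pi^2/\sin^2\pi s$ locally uniformly in $s\notin\Z$. Moreover, $\eps^{-1}B_\theta(s\pm i\alpha T/\pi)$ is asymptotically a Riemann sum for
\[
\int_{\mathbb R}\frac{e^{iyx}\,dx}{4\sinh^2(x/2\mp i\alpha)} .
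\]
Moving the line of integration to $\mathbb R\mp2i\beta$ turns $\sinh^2$ into $-\cosh^2$. Hence, uniformly for bounded $s$ and $y$,
\begin{equation}\label{leg}
B_\theta(s\pm i\alpha T/\pi)=-\eps\bigl(e^{\pm2\beta y}\ell(y)+o(1)\bigr).
\end{equation}

\emph{The induction.} We show that for $|K|=k\ge1$,
\begin{equation}\label{ind}
\begin{aligned}
\varphi_K&=\eps^k\mu^{1-k}\Bigl(\psi_k(s)\prod_{j\in K}e^{-2\beta y_j}\ell(y_j)+o(1)\Bigr)&&\text{in the first chart},\\
\varphi_K&=O(|\mu|^{1-k})&&\text{in the second chart}.
\end{aligned}
\end{equation}
Here $\psi_k$ does not depend on the $y_j$, and the estimates are locally uniform in punctured neighbourhoods of $-s_0$ and $s_0$.

For $k=1$ this follows from \eqref{one} and the estimates for $B_\theta$, with $\psi_1=-1$. For $k\ge2$, write the residues in \eqref{rec} as integrals over small fixed circles. On the circle round $e_1$, the part of the integrand not involving $B$ equals $\eps^k\mu^{1-k}$ times
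\[
\tilde\psi_k(s)\prod_{j\in K}e^{-2\beta y_j}\ell(y_j)+o(1),
\]
for some $\tilde\psi_k$ independent of the $y_j$. On the circle round $e_2$ it is $O(|\mu|^{2-k})$. This is $o(|\eps^{k+1}\mu^{1-k}|)$, because $\mu$ is exponentially small in $1/|\eps|$. The factor involving $B$ is always bounded. It has a limit independent of the $y_j$ when $\zeta$ and $\xi$ lie in the same chart. This proves \eqref{ind}.

Finally, take $\zeta=\frac12$ in \eqref{rec}. The residue at $e_2$ is again negligible. At $e_1$, equation \eqref{leg} supplies the further factor $-\eps(e^{2\beta y_J}\ell(y_J)+o(1))$. The exponentials cancel, leaving
\[
\varphi_J(\tfrac12)=\eps^{r+1}\mu^{1-r}\Bigl(\text{const}\cdot\ell(y_J)\prod_j\ell(y_j)+o(1)\Bigr).
\]
The coefficient of $E_J$ in \eqref{EJ} has a positive limit, and $\mu\sim c\eps\delta$. The result follows.
\end{proof}

The next proposition lets us pass from vertices to edges.

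\begin{prop}\label{euler}
In a labelled quadrangulation of size $n$, any $A$ consecutive integers include some $k$ for which the proportions of vertices and of edges of height at most $k$ differ by $O(1/A+1/n)$.
\end{prop}

\begin{proof}
Choose $k$ so that the number $a$ of edges of height $k$ is at most $2n/A$. We may assume $\min h\le k<\max h$. Consider the subgraph induced by the vertices of height at most $k$. Suppose it has $N_0$ vertices and $N_1$ edges, and contains $N_2$ faces of the quadrangulation. It has at most $a$ components and at most $a$ other faces, so Euler's formula gives $N_0-N_1+N_2=O(a)$. Counting sides of edges gives $2N_1=4N_2+O(a)$. Hence $N_1=2N_0+O(a)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rough}(b)]
It suffices to take $r\ge2$. Fix real numbers $a_1,\dots,a_r$, and put $\theta_j=\kappa a_j/L$. We extract $[t^n]E_J$ using the contour in the proof of \cite[Theorem VI.3]{FS}, on which $|\delta|\ge1/n$. By Proposition \ref{global}, the part of the contour away from $\rho$ contributes an exponentially small multiple of $\rho^{-n}$.

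On the rest $|\eps|\ge c/L$, so Proposition \ref{scaling} applies. Put $\delta=\tau/n$. For fixed $\tau$ we have $\eps L\to\kappa$ and $y_j\to a_j$. Also $|\eps|L=O(1+\log|\tau|)$. By dominated convergence,
\[
[t^n]E_J=\rho^{-n}n^{r-2}L^{-2}\Bigl(\gamma'_r\,\ell(a_1+\dots+a_r)\prod_j\ell(a_j)+o(1)\Bigr),
\]
where $\gamma'_r$ is independent of the $a_j$. When all $a_j=0$, the left side is asymptotic to $n^rZ_n$, so $\gamma'_r=2\kappa$ by part (a). The $v_j$ are distinct with probability tending to $1$. So the joint characteristic function of the $\kappa h(v_j)/L$ tends to $\ell(\sum a_j)\prod\ell(a_j)$, which is that of the $\Lambda_j-\Lambda_0$.

By Proposition \ref{euler} with $A=\lceil\sqrt L\rceil$, the L\'evy distance between the empirical laws of $h/L$ on vertices and on edges tends to $0$. This gives the statement for edges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}(b)]
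Given $v_1\ne v_2$, the probability of a height difference $d$ is $[t^n]G_d/[t^n]\log(q/t)$. Both series are analytic functions of $(t,q)$ near $(\rho,q_c)$, so the limit follows from Propositions \ref{local} and \ref{global}.

Let $q_c<q_2<q_1<1$. By \eqref{G}, the series $q(t)$ has non-negative coefficients, so $|q|\le q_2$ on some $\Delta$-domain. On this domain $|G_d(t)-G_d(\rho)|\le Cq_1^d|\delta|^{1/2}$, with $C$ independent of $d\ge2$. The transfer theorem gives
\begin{equation}\label{tail}
\Pr\bigl(|h(v_1)-h(v_2)|\ge d\bigr)=O(q_1^d),
\end{equation}
uniformly in $n$ and $d$. So with probability close to $1$, almost all vertices have heights in an interval of bounded length. By Proposition \ref{euler}, almost all edges have heights in a bounded enlargement of this interval. Given the unrooted map, the root edge is uniform. Hence $h(v_1)$ is tight.
\end{proof}

Let $h_*$ be a median of the edge heights. These proofs also show that, in probability, $h_*=O(L)$ when $\omega\le2$ and $h_*=O(1)$ when $\omega>2$.

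\section{The extreme heights}

We bound $\max h-h_*$ from below and the \emph{range} $\max h-\min h$ from above. By the last remark and the symmetry $h\mapsto1-h$, this will prove part (c) of both theorems. Call an event \emph{negligible} if its probability under $\PP$ is $O(n^{-A})$ for every $A$. By part (a), a negligible event remains negligible after conditioning on size $n$.

\subsection{The lower bound}

We use the Galton--Watson tree of Section 3. The size of a tree is that of the corresponding map. Since $\mathfrak m<1$, having more than $L^2$ generations is a negligible event.

\begin{prop}\label{many}
Fix $\eta>0$. Let $Y$ be a function of a tree, with values in $[0,M]$ and mean $\bar Y$, and suppose that $N\bar Y\ge Mn^\eta$. Outside a negligible event, the following holds for all $|k|\le2n$. If at least $N$ nodes have height at least $k$, then in some generation the subtrees rooted at such nodes have $Y$-values summing to at least $N\bar Y/(2L^2)$.
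\end{prop}

\begin{proof}
We may assume that some generation contains at least $N/L^2$ of these nodes. Given the tree up to a fixed generation, the subtrees rooted in that generation, with heights measured from their roots, are independent with law $\PP$. By Chernoff's inequality, the probability of failure for a given generation and a given $k$ is at most $\exp(-N\bar Y/(8ML^2))$. Sum this over the generations and over $k$.
\end{proof}

Let $M=n^s$ for fixed $s>0$, and let $H\ge1$. Take $Y$ to be the number of nodes of height at least $H$ if the tree has size at most $M$, and $0$ otherwise. Then $Y\le2M+1$. Two vertices whose heights differ by $H+1$ are incident to two edges whose heights differ by at least $H$, and a pair of edges arises from at most four pairs of vertices. Put $t=\rho(1-L^3/M)$ and $q=q(t)$. By \eqref{Gbound},
\begin{equation}\label{mean}
4E(\rho)\,\bar Y\ge\sum_{m\le M}\rho^m[t^m]G_{H+1}\ge G_{H+1}(t)-e^{-L^3}\ge\tfrac12(1-q)^2q^H-e^{-L^3}.
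\end{equation}
In a map of size $n$, at least $n$ nodes have height at least $h_*$.

Suppose $\omega>2$. Take $s=\eta$ and $H=\lfloor(1-3\eta)L/\log(1/q_c)\rfloor$. Then $\bar Y\ge n^{-1+3\eta-o(1)}$, and Proposition \ref{many} shows that $\max h\ge h_*+H$ with probability tending to $1$. On the other hand, summing \eqref{tail} over pairs of vertices shows that the range is at most $(2+\eta)L/\log(1/q_c)$ with probability tending to $1$. This proves Theorem \ref{flat}(c).

From now on $\omega\le2$. In \eqref{mean} we then have $\eps\sim\kappa/(sL)$. Fix an integer $K\ge3$, and for $i=0,\dots,K-3$ put
\[
s_i=1-\frac{i+2}K,\qquad H_i=\Bigl\lfloor\frac{s_iL^2}{K\kappa}\Bigr\rfloor .
\]
For each pair $(s_i,H_i)$, inequality \eqref{mean} gives $\bar Y\ge n^{-1/K-o(1)}$. Apply Proposition \ref{many} to these pairs in turn. Outside a negligible event, at least $n^{1-i/K-o(1)}$ nodes have height at least $h_*+H_0+\dots+H_{i-1}$, for each $i\le K-2$. The hypothesis is met at each step, since $N\bar Y/M\ge n^{1/K-o(1)}$. Therefore
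\begin{equation}\label{lower}
\max h-h_*\ge\Bigl(\frac{(K-1)(K-2)}{2K^2}-o(1)\Bigr)\frac{L^2}\kappa
\end{equation}
with probability tending to $1$. For large $K$ this is the required bound.

\subsection{Reflection positivity}

We return to the clusters and rings of Section \ref{rings}, but now with non-negative weights. Triangles and vertices have weight $1$. A diagonal has weight $t\omega/2$ if it lies in a bicoloured face, and $t$ otherwise. These weights are invariant under reflection of the heights.

Two vertices are joined by a path in the tree of clusters and rings. This path crosses each of its rings either upwards or downwards. Call a ring \emph{proper} if $p,p'\ge1$. This is so whenever it has at least two vertices on each side. Removing some proper rings of a path cuts the map into discs and annuli, which have one and two empty faces respectively. We mark a side of each empty face, and remember whether the missing ring went up or down from it. This determines the weights of all the diagonals in each piece.

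Gluing two empty faces of degrees $p,p'$ along a ring contributes the number of cyclic words, each divided by its number of symmetries. This number is
\begin{equation}\label{pascal}
\frac1{p+p'}\binom{p+p'}p=\sum_{j\ge1}\Pi_{pj}\Pi_{p'j},\qquad\text{where }\Pi_{pj}=j^{-1/2}\binom{p-1}{j-1}.
\end{equation}
The equality follows by expanding
\[
\log\frac{(1-x)(1-y)}{1-x-y}=-\log\Bigl(1-\frac{xy}{(1-x)(1-y)}\Bigr).
\]
If a family of annuli has total weight $C_{pp'}$ for each pair of degrees, we associate to it the matrix $\Pi^{\tr}C\Pi$. To a family of discs with total weights $c_p$ we associate the row vector $c\Pi$. By \eqref{pascal}, gluing corresponds to matrix multiplication. All entries are non-negative, so sums may be rearranged freely. We use the following families.
\begin{itemize}
\item For $H\ge0$, let $A_H$ be the matrix of annuli between an upward crossing and a later upward crossing $H$ levels higher. In $A_0$ we also include the identity matrix, for the case where the two crossings coincide.
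\item Let $F$ be the matrix of annuli between an upward crossing and the first later crossing one level higher.
\item Let $R$ be the matrix of annuli between an upward crossing and the next crossing at the same level, which is necessarily downward.
\item For $k\ge1$, a \emph{$k$-cap} is a disc with a marked vertex at height $0$, cut off by a proper ring which is the first of level $k+\frac12$ on the path from that vertex. Let $\mathbf c_k$ be the vector of all $k$-caps.
\end{itemize}

Reversing the path shows that $R$ is symmetric. Reflecting the heights shows that $R$ also describes the passage from a downward crossing to the next crossing at the same level. Doing both shows that $A_H$ is symmetric. Decomposing paths at successive crossings gives
\[
A_0=\sum_{m\ge0}R^{2m},\qquad A_H=F^HA_0,\qquad\mathbf c_k=\mathbf c_1F^{k-1}.
\]
It follows that $F^HA_0(F^{\tr})^{H'}=A_{H+H'}$. Next, cut a path from height $0$ to height $H+3$ at its first ring of level $\frac32$ and its last ring of level $H+\frac32$. Both rings are proper, so
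\begin{equation}\label{cAc}
\mathbf c_1A_H\mathbf c_1^{\tr}=G_{H+3}.
\end{equation}

For non-negative vectors define
\[
\langle\mathbf a,\mathbf b\rangle_t=\mathbf aA_0(t)\mathbf b^{\tr}=\sum_{m\ge0}(\mathbf aR^m)(\mathbf bR^m)^{\tr},\qquad\|\mathbf a\|_t^2=\langle\mathbf a,\mathbf a\rangle_t .
\]
The second expression shows that the Cauchy--Schwarz inequality holds. This is a form of reflection positivity \cite{FILS}, with the reflection acting on the heights. Note also that $\|\mathbf a\|_t$ is non-decreasing in $t$.

\begin{prop}\label{contract}
Let $0<t<\rho$. Let $\mathbf a$ be the vector obtained by giving arbitrary non-negative weights to those $k$-caps whose usual weight is not zero. Then
\[
\|\mathbf aF(t)^H\|_t\le q(t)^H\|\mathbf a\|_t .
\]
\end{prop}

\begin{proof}
By monotone convergence we may assume that only finitely many caps are used. Then $\mathbf a\le C\mathbf c_k(t)$ entrywise, for some $C$. Put $N_H=\|\mathbf aF^H\|_t^2=\mathbf aA_{2H}\mathbf a^{\tr}$. By \eqref{cAc} and \eqref{Gbound},
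\[
N_H\le C^2G_{2H+2k+1}\le C^2q^{2H}.
\]
Since $N_H=\langle\mathbf a,\mathbf aF^{2H}\rangle_t$, we also have $N_H^2\le N_0N_{2H}$. Iterating this $m$ times gives
\[
N_H\le N_0^{1-2^{-m}}\bigl(C^2q^{2^{m+1}H}\bigr)^{2^{-m}}.
\]
Let $m\to\infty$.
\end{proof}

\subsection{The upper bound}

Proposition \ref{contract} allows us to decrease $t$ as a path climbs into smaller and smaller parts of the map.

\begin{prop}\label{upper}
For every $x>1$ there is $\eta>0$ such that
\[
\PP\bigl(\text{size}\le2n,\ \text{range}\ge xL^2/\kappa\bigr)\le n^{-1-\eta+o(1)}.
\]
\end{prop}

\begin{proof}
Maps of size at most $2n$ with range at least $L^3$ form a negligible event. This follows from \eqref{Gbound} with $t=\rho(1-1/n)$ and $d=\lfloor L^3\rfloor$. We discard these maps.

Take $\eta>0$ small, and put $H=\lfloor\eta^3L^2/\kappa\rfloor$. Let $K$ be the least integer with
\[
(2-\eta)\eta^3K>(1+2\eta)^2 .
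\]
If $\eta$ is small enough, then $2(KH+3)\le xL^2/\kappa$ for large $n$. In a map of range at least $xL^2/\kappa$, every vertex is then at least $KH+3$ below the maximum or at least $KH+3$ above the minimum. A map has at most twice as many edges as vertices. So, by symmetry, it suffices to bound the weight at $t=\rho$ of unrooted maps of size at most $2n$ which have a marked vertex $v$ at height $0$ and satisfy $\max h\ge KH+3$.

In such a map, follow the path from $v$ to a highest vertex. For $0\le i\le K$, let $\Gamma_i$ be its first ring of level $iH+\frac32$. These rings are proper. Let $m_i$ be the number of vertices beyond $\Gamma_i$. The disc beyond $\Gamma_i$ has $m_i-1$ diagonals, as we see by filling its empty face with a single vertex and applying Euler's formula. Let $s_{i+1}$ be the least multiple of $\eta$ with $n^{s_{i+1}}>m_i$. Then
\[
1+2\eta\ge s_1\ge s_2\ge\dots\ge s_{K+1}\ge\eta .
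\]
We claim that for some $j\in\{1,\dots,K\}$,
\begin{equation}\label{bad}
s_{j+1}+\sum_{i=1}^j\frac{\eta^3}{s_i}>1+2\eta .
\end{equation}
Otherwise the numbers $y_j=1+2\eta-\sum_{i\le j}\eta^3/s_i$ satisfy $y_j\ge s_{j+1}\ge\eta$ for $0\le j\le K$. Then $0<y_{j+1}\le y_j-\eta^3/y_j$ for $j<K$, and so $y_{j+1}^2\le y_j^2-(2-\eta)\eta^3$. This contradicts the choice of $K$.

The number of sequences $(s_1,\dots,s_{j+1})$ satisfying \eqref{bad} is bounded, so we may fix one. Mark a second vertex beyond $\Gamma_j$. There are at least $n^{s_{j+1}-\eta}$ ways to do this. Put $t_0=\rho$ and $t_i=\rho(1-n^{-s_i})$, so that $t_0\ge t_1\ge\dots\ge t_j$. The annulus between $\Gamma_{i-1}$ and $\Gamma_i$ has at most $n^{s_i}$ diagonals. Its weight at $\rho$ is therefore at most $4$ times its weight at $t_i$. The same holds for the disc beyond $\Gamma_j$, with $t_j$. So the total weight of these doubly marked maps is at most
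\begin{equation}\label{product}
4^{j+1}\bigl\langle\mathbf c_1(\rho)F(t_1)^H\cdots F(t_j)^H,\ \mathbf d\bigr\rangle_{t_j}.
\end{equation}
Here $\mathbf d$ is the vector, at $t_j$, of the following discs. They lie beyond a proper upward crossing, and have a marked vertex whose height is within $L^3$ of the level of that crossing. The path to this vertex makes no further proper upward crossing at that level.

The quantity $\|\mathbf d\|_{t_j}^2$ counts doubly marked maps, cut at the first and last proper upward crossings of some level. Each map is counted for at most $2L^3+1$ levels. So $\|\mathbf d\|_{t_j}^2\le(2L^3+1)\sum_dG_d(\rho)=O(L^3)$. Also $\|\mathbf c_1(\rho)\|_\rho^2=G_3(\rho)\le1$.

Apply the Cauchy--Schwarz inequality to \eqref{product}. Then apply Proposition \ref{contract} and the inequality $\|\cdot\|_{t_i}\le\|\cdot\|_{t_{i-1}}$ alternately, for $i=j,\dots,1$. By Proposition \ref{local}, the resulting bound is
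\[
O(L^{3/2})\prod_{i=1}^jq(t_i)^H=n^{-\sum_{i\le j}\eta^3/s_i+o(1)}.
\]
Dividing by $n^{s_{j+1}-\eta}$ and using \eqref{bad} gives $n^{-1-\eta+o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rough}(c)]
In view of \eqref{lower}, it remains to pass from size at most $2n$ in Proposition \ref{upper} to size exactly $n$. Fix $x>1$, take $\eta<1$ as in that proposition, and put $M=n^{1-\eta/3}$. Call a set of nodes \emph{wide} if two of their heights differ by at least $xL^2/\kappa$. Call a tree \emph{medium} if its size lies in $[M,2M]$. By part (a), each size in this interval has probability $M^{-2+o(1)}$, so a tree is medium with probability $M^{-1+o(1)}$.

A \emph{context} is a tree with one distinguished node whose descendants have not been generated. Its weight is the product of the probabilities of the choices made at the other nodes, and its size is the total size of their cores. Let $P$ be the total weight of wide contexts with size in $[n-2M,n-M]$.

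Apply Proposition \ref{many} with $Y$ the indicator of medium trees. Outside a negligible event, a tree of size $n$ has three disjoint medium subtrees. If the tree is wide, one of these can be removed so as to leave a wide context. Therefore, up to a negligible term,
\[
\PP(\text{size}=n,\ \text{wide})\le PM^{-2+o(1)}.
\]

Conversely, grafting any medium tree onto one of these contexts gives a wide tree of size at most $2n$. Such a tree has at most $2n/M$ medium subtrees rooted in each generation. Outside a negligible event it has at most $L^2$ generations. By Proposition \ref{upper},
\[
PM^{-1+o(1)}\le\frac{2nL^2}M\,n^{-1-\eta+o(1)}.
\]
Hence $P\le n^{-\eta+o(1)}$, and $\PP(\text{size}=n,\ \text{wide})\le n^{-2-\eta/3+o(1)}$. This is $o(\PP(\text{size}=n))$. Since the ranges of the vertex heights and of the node heights differ by $1$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{EO}]
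The 4-valent case is $\omega=1$, by duality. For the general case we use the bijection of Ambj{\o}rn and Budd \cite{AB}, as stated in \cite[Section 2.2]{BE25}. Take a rooted labelled quadrangulation of size $n$ with no bicoloured face. In each face, with heights $k-1,k,k+1,k$, draw an edge from the highest corner to the next corner round the face. Then delete the old edges and the local minima. This is a bijection onto the rooted maps with $n$ edges whose root vertex has height $1$ and whose heights change by $\pm1$ along each edge. These are the duals of the rooted planar Eulerian orientations with $n$ edges \cite[Proposition 2.1]{EG}.

The bijection preserves the maximum and increases the minimum by $1$. A uniform edge of the new map lies in a uniform face of the old one. So its height is within $1$ of that of a uniform old edge. The result follows from Theorem \ref{rough} with $\omega=0$.
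\end{proof}

\section{Conclusion}

For $0\le\omega\le2$, the height profile of the six-vertex model on a random planar map is asymptotically deterministic up to translation. It is logistic, on the scale $\log n/\kappa$, and the range of the heights is asymptotic to $\log^2n/\kappa$. The counting exponents are the same throughout this interval, but the heights distinguish its points through $\kappa=2\pi\arccos(-\omega/2)$. For $\omega>2$ the heights are localised, and the counting exponent is that of undecorated maps.

We have not determined the fluctuations of the maximum. Nor do our results address the conjectured convergence of the map and its macroscopic level lines to critical Liouville quantum gravity when $\omega<2$.

\end{document}
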